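\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ai{\hat\imath}
\newcommand\tr{\operatorname{tr}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\Fl{\mathrm{Flux}}
\newcommand\Ham{\mathrm{Ham}}
\newcommand\Sympo{\mathrm{Symp}_0}
\newcommand\cS{\mathcal{S}}
\def\co{\colon\thinspace}

\title{Flux, Abel--Jacobi maps and the symplectic cone of a product of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

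\begin{document}
\maketitle

\begin{abstract}
We study which cohomology classes on a product of closed surfaces of genera $g,h\geq 2$ contain symplectic forms.
For $h\geq 2g$, we show that a class contains a symplectic form that is positive on both factors if and only if its square and its two areas are positive.
For all other genera the same is true outside a set of measure zero.
This confirms T.-J.~Li's conjectural description of the symplectic cone for these classes.
When $h$ is large compared with $g$, we also confirm it for almost every class in two regions where one factor has negative area.
The construction treats the mixed part of a class as a flux homomorphism and controls its curvature with Abel--Jacobi maps.
\end{abstract}

\section{Introduction}

\subsection{Background}
The \emph{symplectic cone} of a closed oriented $4$--manifold $X$ is the open set of classes in $H^2(X;\R)$ that contain a symplectic form inducing the orientation.
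We call these classes \emph{symplectic}.
Suppose $X$ is a minimal surface of general type with $p_g>0$ and canonical class $K$.
By theorems of Taubes~\cite{taubes} and Witten~\cite{witten}, every symplectic class $\alpha$ satisfies
\begin{equation}\label{eq:li}
\alpha^2>0\quad\text{and}\quad K\cdot\alpha\neq 0.
\end{equation}
Li~\cite{li} asked whether these conditions are also sufficient, and we refer to the affirmative answer as Li's conjecture.

The symplectic cone has been determined for manifolds with $b^+=1$ by Li--Liu~\cite{liliu}, for torus bundles over the torus by Geiges~\cite{geiges}, and for the product of a torus with a surface by Dorfmeister--Li~\cite{dl} and Friedl--Vidussi~\cite{fv}.
In this paper we consider the next case of a product.
Let $F$ and $B$ be closed oriented surfaces of genera $g\geq2$ and $h\geq2$, and let $X=B\times F$.

By the K\"unneth formula, a class $\alpha\in H^2(X;\R)$ is a triple $(a,b,\phi)$.
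Here $a=\alpha([F])$ and $b=\alpha([B])$ are the areas of the factors, and the mixed part is a homomorphism
\[\phi\co H_1(B;\Z)\to H^1(F;\R).\]
We call $\phi$ the \emph{flux} of $\alpha$, for a reason explained in Section~\ref{ss:flux}.
We have
\[K\cdot\alpha=(2h-2)a+(2g-2)b.\]
After changing the sign of $\alpha$ and possibly exchanging the factors, a class satisfying~\eqref{eq:li} has either $a,b>0$, or else $a>0\geq b$ and $|b|/a<(h-1)/(g-1)$.

Several sources of symplectic classes on $X$ are known.
Thurston's construction~\cite{thurston} applies when $a>0$ and $b$ is sufficiently large, without a sharp bound.
One can add the real part of a holomorphic $2$--form to a K\"ahler form, or deform such a real part; see Dr\u{a}ghici~\cite{draghici}, and see Li--Ning~\cite{lining} for recent work on forms that tame complex structures.
One can also take fiber sums of copies of $T^2\times F$, as in~\cite{dl}, which requires a separate inequality for each summand.
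We are not aware of an earlier result that reaches the bound $\alpha^2>0$ for arbitrary flux when both genera are at least two.

\subsection{Classes that are positive on both factors}
Call a symplectic form on $X$ \emph{bipositive} if it induces the product orientation and restricts to a positive area form on every $\{p\}\times F$ and every $B\times\{q\}$.

\begin{maintheorem}\label{mt:all}
Suppose $h\geq 2g$.
A class $\alpha=(a,b,\phi)$ contains a bipositive symplectic form if and only if $a>0$, $b>0$ and $\alpha^2>0$.
\end{maintheorem}

In particular, for these genera Li's conjecture holds for every class with $ab>0$.
For the remaining genera we lose only a thin set of classes.

\begin{maintheorem}\label{mt:general}
Let $g,h\geq2$, and let $\alpha=(a,b,\phi)$ have $a>0$, $b>0$ and $\alpha^2>0$.
Then $\alpha$ contains a bipositive symplectic form in each of the following cases:
\begin{enumerate}
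\item the image of $\phi$ spans a subspace of dimension at most $h$;
\item $\phi$ is not injective, as happens when $\alpha$ is rational and $h>g$;
\item $\phi$ lies outside a certain countable union of proper algebraic subsets.
\end{enumerate}
In all cases, the pullback of $\alpha$ to $\widetilde B\times F$ contains such a form, for any connected double cover $\widetilde B\to B$.
\end{maintheorem}

Complex geometry does not account for these classes.
Proposition~\ref{pr:tame} shows that a nonempty open set of them contains no form taming any product complex structure.

\subsection{Classes with a factor of nonpositive area}
Call $\phi$ \emph{generic} if every subgroup of $H_1(B;\Z)$ of rank $2g+1$ has dense image.
Almost every $\phi$ is generic.

\begin{maintheorem}\label{mt:negative}
There is an absolute constant $k\geq1$ with the following property.
A class $\alpha=(a,b,\phi)$ with $a>0\geq b$ and generic flux is symplectic if either
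\begin{equation}\label{eq:wall}
\frac{|b|}{a}\leq\frac{h-1}{g-1}-5\quad\text{and}\quad \alpha^2>2a(a+|b|),
\end{equation}
or
\begin{equation}\label{eq:volume}
\frac{|b|}{a}\leq\frac{h-2g-1-k}{k(g-1)}\quad\text{and}\quad\alpha^2>0.
\end{equation}
\end{maintheorem}

Condition~\eqref{eq:wall} comes within an additive constant of Taubes's bound on $|b|/a$, at some cost in volume.
Condition~\eqref{eq:volume} has the sharp bound on volume, and for large $h$ it reaches a fixed fraction of Taubes's bound.

We do not prove Li's conjecture for all classes on $X$.
We leave open the classes with $ab\leq0$ that Theorem~\ref{mt:negative} does not cover.
When neither genus is at least twice the other, we also leave open a set of measure zero with $ab>0$; see Remark~\ref{re:exception}.

\subsection{The method}
One step of our construction parallels a step in Day's use of the Jacobian to measure flux~\cite{day}.
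Day chooses closed $1$--forms on a surface whose wedge products have a fixed sign, and then applies Moser's theorem.
This gives an Abel--Jacobi map that pulls the intersection form back to a prescribed area form, so that areas on the surface can be computed in a flat torus.

We replace the intersection form by an arbitrary constant $2$--form $\beta$ on the Jacobian, which may be degenerate or indefinite.
We then look for an Abel--Jacobi map such that the pullback of $\beta$ has one sign, up to an error of small total area.
Section~\ref{se:aj} shows that such a map exists unless $\beta$ has a special arithmetic form.
We use this twice.
On $B$, we apply it to the cup product of fluxes, which divides that quantity among the handles of $B$ with no cancellation.
On $F$, we apply it to the pair of fluxes carried by each handle.

Assembling a form one handle at a time is an explicit version of Gompf's fiber sum~\cite{gompf}, as used by Dorfmeister--Li.
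Changing a symplectic basis to make the areas of all handles positive is an idea from Kapovich's proof~\cite{kapovich} of Haupt's theorem~\cite{haupt}, which concerns forms of rank two.
The flat bundles in the proof of Theorem~\ref{mt:negative} come from Kotschick--Morita~\cite{km1,km2}, and the other model used there is an instance of Lalonde--McDuff inflation~\cite{lm}.

\subsection{Layout of the paper}
Section~\ref{se:prelim} fixes notation and recalls the standard results we need.
Section~\ref{se:aj} constructs the Abel--Jacobi maps.
Theorems~\ref{mt:all} and~\ref{mt:general} are proved in Section~\ref{ss:bipositive}, and the comparison with complex structures is in Section~\ref{ss:tame}.
Section~\ref{se:negative} proves Theorem~\ref{mt:negative}.

\section{Preliminaries and Conventions}\label{se:prelim}
Surfaces are closed, connected and oriented.
Inequalities between forms of top degree are pointwise.
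We omit pullbacks from the factors of a product, and we write $c^+=\max(c,0)$.

\subsection{Surfaces}
Let $\ai$ denote the algebraic intersection form on the first homology of a surface.
A \emph{symplectic basis} is an integral basis $x_1,y_1,\ldots,x_n,y_n$ with $\ai(x_j,y_j)=1$ and all other pairs orthogonal.
Any primitive vector is the first member of some symplectic basis.
Any symplectic basis is represented by simple closed curves such that $x_j$ meets $y_j$ once transversely and there are no other intersections~\cite{fm}.

We use the following form of Moser's theorem~\cite{ms}.
\begin{theorem}[Moser]\label{th:moser}
If two area forms on a surface have equal total area, then one is the pullback of the other by a diffeomorphism isotopic to the identity.
\end{theorem}

For a real alternating form $\beta$ on the first homology, put
\[\tr\beta=\sum_j\beta(x_j,y_j).\]
If $A$ is the endomorphism with $\beta(u,v)=\ai(Au,v)$, then the trace of $A$ is $2\tr\beta$.
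So $\tr\beta$ does not depend on the symplectic basis.

\subsection{Classes on a product}
Let $x_j^*,y_j^*\in H^1(B;\R)$ be dual to a symplectic basis.
Our convention is that the mixed part of $\alpha=(a,b,\phi)$ is
\[\sum_j \big(x_j^*\wedge\phi(x_j)+y_j^*\wedge\phi(y_j)\big).\]
Define an alternating form on $H_1(B;\Z)$ by
\[\beta_\phi(u,v)=\int_F\phi(u)\wedge\phi(v).\]
Squaring $\alpha$ gives
\begin{equation}\label{eq:square}
\alpha^2=2(ab-\tr\beta_\phi).
\end{equation}

\subsection{Flux}\label{ss:flux}
Let $\rho$ be an area form on $F$, and let $\Sympo(F)$ be the identity component of the group preserving $\rho$.
For $f\in\Sympo(F)$, the class $\Fl(f)\in H^1(F;\R)$ assigns to a loop the area that it sweeps out under an isotopy from the identity to $f$.
Any smooth isotopy gives the same answer, since the identity component of the diffeomorphism group is contractible (Earle--Eells~\cite{ee}).

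\begin{theorem}[Banyaga~\cite{banyaga}]\label{th:banyaga}
The map $\Fl\co\Sympo(F)\to H^1(F;\R)$ is a surjective homomorphism, and its kernel $\Ham(F)$ is perfect.
\end{theorem}

A homomorphism $\pi_1(B)\to\Sympo(F)$ defines a flat $F$--bundle over $B$.
By the Earle--Eells theorem, this bundle is smoothly isomorphic to $B\times F$.
The form $\rho$ on $\widetilde B\times F$, where $\widetilde B$ is the universal cover, descends to a closed form $\nu$ on $B\times F$.
It is positive on the fibers and satisfies $\nu\wedge\nu=0$.

Let $u$ and $\delta$ be loops in $B$ and $F$.
Cutting the torus $u\times\delta$ along a fiber shows that the integral of $\nu$ over it is the area swept out by $\delta$ under the holonomy around $u$.
So, up to an overall sign, the mixed part of $[\nu]$ is the composition of the holonomy with $\Fl$.

\subsection{Fiber sums}
For any surface $B_0$, let $\cS(B_0)$ be the set of classes $(1,b,\phi)$ on $B_0\times F$ that contain a symplectic form which is positive on the fibers $\{p\}\times F$ and induces the product orientation.
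This set is open in the hyperplane $a=1$.
The following is a case of Gompf's construction~\cite{gompf}.

\begin{lemma}\label{le:sum}
If $(1,b_i,\phi_i)\in\cS(B_i)$ for $i=0,1$, then $(1,b_0+b_1,\phi_0\oplus\phi_1)$ is a symplectic class on $(B_0\#B_1)\times F$.
\end{lemma}

\begin{proof}
Fix an area form $\rho$ on $F$ of area one.
Apply Theorem~\ref{th:moser} and the symplectic neighborhood theorem to one fiber, using the product framing of its normal bundle.
After an isotopy, the form on $B_i\times F$ equals $\rho+\kappa_i$ over a disk in $B_i$, where $\kappa_i$ is an area form on that disk.

Remove a smaller disk from each $B_i$ and join the two boundary circles by an annulus.
Extend $\kappa_0$ and $\kappa_1$ to an area form $\kappa$ on the annulus whose total area is the area removed.
Use $\rho+\kappa$ over the annulus.
The result is symplectic.
We identify its class by integrating over $F$, over $B_0\#B_1$, and over tori $u\times\delta$ with $u$ disjoint from the disks.
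\end{proof}

\section{Constructions of Abel--Jacobi maps}\label{se:aj}

\subsection{Balanced forms}
Let $L$ be the integral first homology of a surface of genus $n\geq2$, and let $\beta$ be a real alternating form on $L$.
Given a symplectic basis, we write $c_j=\beta(x_j,y_j)$.

\begin{definition}
The form $\beta$ is \emph{balanced} if for each $\epsilon>0$ there is a symplectic basis with
\[\sum_j|c_j|<|\tr\beta|+\epsilon.\]
It is \emph{exceptional} if $\beta=r\ai+m\beta_0$ for an integral form $\beta_0$ and real numbers $r$ and $m>0$ such that
\[r\notin m\Z\quad\text{and}\quad|\tr\beta|<(n-1)m.\]
\end{definition}

Since $c^+=(|c|+c)/2$, a balanced form has bases in which $\sum_jc_j^+$ is arbitrarily close to $(\tr\beta)^+$.
This subsection is devoted to the following statement.

\begin{proposition}\label{pr:balanced}
Every form that is not exceptional is balanced.
\end{proposition}

For a primitive vector $x\in L$, define a subgroup of $\R$ by
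\[M(x)=\{\beta(x,v): v\in L,\ \ai(x,v)=0\}.\]
We prove two claims about these groups.

\begin{claim}\label{cl:move}
If $\mu>0$ lies in some $M(x)$, then there is a symplectic basis with $0\leq c_j<\mu$ for all $j\geq2$.
\end{claim}

\begin{proof}
Put $x_1=x$ and $\ell=\beta(x_1,\cdot)$.
Choose $y_1$ with $\ai(x_1,y_1)=1$, and let $L'$ be the orthogonal complement of $x_1$ and $y_1$.
Since $\ell(x_1)=0$, we have $M(x)=\ell(L')$.
So there is a primitive $x_2\in L'$ with $0<|\ell(x_2)|\leq\mu$.
Extend it to a symplectic basis of $L'$.

For $j\geq3$, the restriction of $\ell$ to $\Z x_j+\Z y_j$ either has a kernel or has dense image.
In both cases we can change the symplectic basis of this summand so that $|\ell(x_j)|\leq\mu$.
If $\ell(x_j)=0$, replace $x_j$ by $x_j+x_2$ and $y_2$ by $y_2-y_j$.
The basis remains symplectic, and we now have $0<|\ell(x_j)|\leq\mu$ for all $j\geq2$.

For any integers $k_2,\ldots,k_n$, the substitution
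\[y_1\mapsto y_1+\sum_{j\geq2}k_jx_j,\qquad y_j\mapsto y_j+k_jx_1\quad(j\geq2)\]
gives another symplectic basis.
For $j\geq2$, it replaces $c_j$ by $c_j-k_j\ell(x_j)$.
A suitable choice of $k_j$ puts this number in $[0,\mu)$.
\end{proof}

\begin{claim}\label{cl:discrete}
Suppose that the groups $M(x)$ are not all zero, and that the infimum $\mu_0$ of their positive elements is positive.
Then there are $m>0$ and $r\in\R$ such that $m$ lies in some $M(x)$ and $\beta-r\ai$ takes values in $m\Z$.
\end{claim}

\begin{proof}
Each $M(x)$ is discrete.
Choose a primitive $x_1$ such that $M(x_1)=m\Z$ with $0<m<2\mu_0$.
Any $M(z)$ that contains $m$ then equals $m\Z$, because its positive generator exceeds $m/2$.

Choose $y_1$ and $L'$ as in the previous proof.
The restriction of $\beta(x_1,\cdot)$ to $L'$ is $m\,\ai(\cdot,y_2)$ for some primitive $y_2\in L'$.
Complete this to a symplectic basis.
Then $\beta(x_1,x_2)=m$, and $\beta(x_1,w)=0$ for each basis vector $w$ other than $x_2$ and $y_1$.
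Put $r=\beta(x_2,y_2)$, and let $\gamma$ be the reduction of $\beta-r\ai$ modulo $m\Z$.
We must show that $\gamma=0$.

Let $w$ be zero or a basis vector other than $x_2$ and $y_1$.
The vector $x_2+w$ is primitive and orthogonal to $x_1$, and $\beta(x_1,x_2+w)=m$.
Hence $M(x_2+w)=m\Z$, so
\begin{equation}\label{eq:kernel}
\gamma(x_2+w,v)=0\quad\text{whenever}\quad\ai(x_2+w,v)=0.
\end{equation}

Taking $w=0$ and using $\gamma(x_2,y_2)=0$, we find that $x_2$ is in the kernel of $\gamma$.
Taking $w=y_2$, we find that $\gamma(y_2,v)=0$ for every basis vector $v$ other than $x_2$ and $y_2$.
So $y_2$ is in the kernel as well.

For each remaining $w$ we have $\ai(x_2+w,y_2)=1$.
Any $v$ can therefore be made orthogonal to $x_2+w$ by adding a multiple of $y_2$, and~\eqref{eq:kernel} shows that $w$ is in the kernel.
Thus the kernel contains every basis vector except possibly $y_1$.
Since $\gamma$ is alternating, it is zero.
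\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:balanced}]
Both definitions are unchanged when we negate $\beta$, so assume $\tr\beta\geq0$.

Suppose first that every $M(x)$ is zero.
In any symplectic basis and for $j\geq2$, we then have
\[0=\beta(x_1+x_j,\,y_1-y_j)=c_1-c_j.\]
So the $c_j$ all have the same sign, and $\beta$ is balanced.

Otherwise, let $\mu>0$ lie in some $M(x)$, and take the basis from Claim~\ref{cl:move}.
It satisfies
\[c_1\geq\tr\beta-(n-1)\mu\quad\text{and}\quad\sum_j|c_j|=\tr\beta+2(-c_1)^+.\]
If $\mu$ can be taken arbitrarily small, then $\beta$ is balanced.
If not, take $m$ and $r$ from Claim~\ref{cl:discrete} and use $\mu=m$.
Since $\beta$ is not exceptional, either $\tr\beta\geq(n-1)m$ or $r\in m\Z$.
In the first case $c_1\geq0$.
In the second case every $c_j$ is in $m\Z$, so $c_j=0$ for $j\geq2$ and $c_1=\tr\beta\geq0$.
In both cases $\sum_j|c_j|=\tr\beta$.
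\end{proof}

\subsection{Ruling out exceptional forms}

\begin{lemma}\label{le:criteria}
The form $\beta$ is balanced if it has rank at most $n$, or if its kernel contains a nonzero element of $L$.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:balanced}, it is enough to show that $\beta$ is not exceptional.
Suppose it is, and write $\beta=r\ai+m\beta_0$ as in the definition.

If the kernel meets $L$, choose a primitive $u$ in the kernel and $v\in L$ with $\ai(u,v)=1$.
Then $r=-m\beta_0(u,v)$ lies in $m\Z$, which is a contradiction.

Now suppose that the rank is at most $n$.
Since $\ai$ is unimodular, there is an endomorphism $T$ of $L$ with $\beta_0(u,v)=\ai(Tu,v)$.
Put $\lambda=-r/m$, so that
\[\beta(u,v)=m\,\ai\big((T-\lambda)u,v\big).\]
Then $\lambda$ is an eigenvalue of $T$ of multiplicity at least $n$.
It is an algebraic integer that is not in $\Z$, so it has a Galois conjugate $\lambda'\neq\lambda$.
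This conjugate is an eigenvalue of the same multiplicity.

As $L$ has rank $2n$, the characteristic polynomial of $T$ must be $(t-\lambda)^n(t-\lambda')^n$.
Hence $\lambda$ is a real quadratic integer.
The discriminant $(\lambda-\lambda')^2$ is a positive nonsquare congruent to $0$ or $1$ modulo $4$, so it is at least $5$.
Therefore
\[|\tr\beta|=\tfrac12\,mn\,|\lambda-\lambda'|\geq\tfrac{\sqrt5}{2}\,mn>(n-1)m,\]
which is again a contradiction.
\end{proof}

\subsection{Pulling back constant forms}
The Jacobian of a surface $S$ is the torus $\Jac(S)=H_1(S;\R)/H_1(S;\Z)$.
Classes in $H^1(S;\R)$ are constant $1$--forms on $\Jac(S)$, and alternating forms on $H_1(S;\Z)$ are constant $2$--forms.
By an \emph{Abel--Jacobi map} we mean a smooth map $J\co S\to\Jac(S)$ that induces the identity on first homology.

\begin{lemma}\label{le:forms}
Given a symplectic basis of $H_1(S;\Z)$, there are closed forms $u_j,v_j$ representing $x_j^*,y_j^*$ such that $u_j\wedge v_j\geq0$, $\int_Su_j\wedge v_j=1$, and forms with different indices have disjoint supports.
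\end{lemma}

\begin{proof}
Represent the basis by curves as in Section~\ref{se:prelim}.
Near the point $x_j\cap y_j$, choose oriented coordinates $(s,t)$ in which $x_j$ is the $s$--axis and $y_j$ is the $t$--axis.
Extend $s$ to a transverse coordinate on a thin annulus around $y_j$, and extend $t$ in the same way around $x_j$.
Let $f\geq0$ be a narrow bump function with integral one.
Put $u_j=f(s)\,ds$ and $v_j=f(t)\,dt$.
\end{proof}

The next statement is our version of the symplectic Abel--Jacobi map in~\cite{day}.

\begin{proposition}\label{pr:aj}
Let $\beta$ be a balanced form on $H_1(S;\Z)$, and let $\rho$ be an area form on $S$ with $\int_S\rho>(\tr\beta)^+$.
Then there is an Abel--Jacobi map $J$ with $J^*\beta<\rho$.
\end{proposition}

\begin{proof}
Choose a symplectic basis with $\sum_jc_j^+<\int_S\rho$.
Integrating the forms of Lemma~\ref{le:forms} from a basepoint defines an Abel--Jacobi map $J_0$ with $J_0^*x_j^*=u_j$ and $J_0^*y_j^*=v_j$.
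Products of forms with different indices vanish, so
\[J_0^*\beta=\sum_jc_j\,u_j\wedge v_j.\]
There is an $\epsilon>0$ such that the area form
\[\rho'=\sum_jc_j^+\,u_j\wedge v_j+\epsilon\rho\]
has the same total area as $\rho$.
We have $J_0^*\beta<\rho'$.
By Theorem~\ref{th:moser}, there is a diffeomorphism $\psi$ isotopic to the identity with $\psi^*\rho'=\rho$.
Take $J=J_0\circ\psi$.
\end{proof}

\begin{corollary}\label{co:pair}
Let $\xi,\eta\in H^1(F;\R)$, and let $\rho$ be an area form on $F$ with $\int_F\rho>(\int_F\xi\wedge\eta)^+$.
Then $\xi$ and $\eta$ have closed representatives whose wedge product is less than $\rho$.
\end{corollary}

\begin{proof}
The constant form $\xi\wedge\eta$ on $\Jac(F)$ has trace $\int_F\xi\wedge\eta$.
Its rank is at most $2\leq g$, so it is balanced by Lemma~\ref{le:criteria}.
Take $J^*\xi$ and $J^*\eta$, with $J$ as in Proposition~\ref{pr:aj}.
\end{proof}

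\section{Symplectic forms that are positive on both factors}

\subsection{The construction}\label{ss:bipositive}

\begin{proposition}\label{pr:main}
Let $\alpha=(a,b,\phi)$ have $a>0$, $b>0$ and $\alpha^2>0$.
If $\beta_\phi$ is balanced, then $\alpha$ contains a bipositive symplectic form.
\end{proposition}

\begin{proof}
By Equation~\eqref{eq:square}, we have $ab>(\tr\beta_\phi)^+$.
So there is a symplectic basis of $H_1(B;\Z)$ for which the numbers $c_j=\beta_\phi(x_j,y_j)$ satisfy $\sum_jc_j^+<ab$.
Choose $b_j>0$ such that
\[ab_j>c_j^+\quad\text{and}\quad\sum_jb_j<b.\]
Let $u_j,v_j$ be the forms on $B$ given by Lemma~\ref{le:forms}.
Let $\kappa$ be an area form on $B$ of area $b-\sum_jb_j$, and let $\rho$ be an area form on $F$ of area $a$.

For each $j$, apply Corollary~\ref{co:pair} to the area form $b_j\rho$.
We get closed forms $\xi_j,\eta_j$ on $F$ that represent $\phi(x_j),\phi(y_j)$ and satisfy $\xi_j\wedge\eta_j<b_j\rho$.
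Define
\[\omega=\rho+\kappa+\sum_j\big(b_j\,u_j\wedge v_j+u_j\wedge\xi_j+v_j\wedge\eta_j\big).\]
This form is closed and represents $\alpha$.
It restricts to $\rho$ on each copy of $F$, and to the area form $\kappa+\sum_jb_j\,u_j\wedge v_j$ on each copy of $B$.
Terms with different indices have disjoint supports, so
\[\tfrac12\,\omega\wedge\omega=\kappa\wedge\rho+\sum_ju_j\wedge v_j\wedge(b_j\rho-\xi_j\wedge\eta_j).\]
The first term is positive and the others are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:general}]
By Proposition~\ref{pr:main}, it suffices to show that $\beta_\phi$ is balanced.
In case~(1) its rank is at most $h$, and in case~(2) its kernel contains a nonzero integral class.
So Lemma~\ref{le:criteria} applies in both cases.
If $\alpha$ is rational and $h>g$, then $\phi$ maps $\Z^{2h}$ to $\mathbb{Q}^{2g}$ and cannot be injective.

For case~(3), note that every exceptional form lies in one of the countably many subspaces $\R\ai+\R\beta_0$ with $\beta_0$ integral.
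The forms $\beta_\phi$ include all forms of rank two.
They therefore span the space of alternating forms, which has dimension at least six.
Hence the condition $\beta_\phi\in\R\ai+\R\beta_0$ is a nontrivial system of quadratic equations in $\phi$.
Outside the union of the solution sets, $\beta_\phi$ is balanced by Proposition~\ref{pr:balanced}.

Finally, the pullback of $\alpha$ to $\widetilde B\times F$ has positive areas and positive square.
Its flux factors through $H_1(\widetilde B;\Z)\to H_1(B;\Z)$.
This map is not injective because $\widetilde B$ has genus $2h-1>h$, so case~(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:all}]
The three inequalities are necessary by the definition of a bipositive form.
They are sufficient by case~(1) of Theorem~\ref{mt:general}, since $H^1(F;\R)$ has dimension $2g\leq h$.
\end{proof}

\begin{remark}\label{re:exception}
Forms that are not balanced do occur.
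Let $g=h=2$, and let $\phi$ send $x_1,y_1,x_2,y_2$ to $tx_1^*,ty_1^*,ty_2^*,tx_2^*$, where $t>0$.
Then $\tr\beta_\phi=0$, but $t^{-2}\beta_\phi$ is congruent to $\ai$ modulo $2$.
So $|c_j|\geq t^2$ in every symplectic basis.
Li's conjecture predicts that $(a,b,\phi)$ is symplectic for all $a,b>0$, while our construction needs $ab>t^2$.
\end{remark}

\subsection{Comparison with complex structures}\label{ss:tame}
Write $\beta_\phi(u,v)=\ai(Au,v)$.
Let $\sigma(\phi)$ be half the sum of the absolute values of the complex eigenvalues of $A$, counted with multiplicity.

\begin{proposition}\label{pr:tame}
If $\alpha=(a,b,\phi)$ contains a symplectic form that tames a product complex structure on $B\times F$ inducing the given orientation, then
\[2ab>\sigma(\phi)+\tr\beta_\phi.\]
\end{proposition}

\begin{proof}
Write the form as $\omega=\omega^{1,1}+\Omega+\bar\Omega$, where $\Omega$ has type $(2,0)$.
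Taming means that $\omega^{1,1}$ is positive.
The $(2,0)$ part of the class $\alpha$ is the $L^2$ projection of $\Omega$ to the holomorphic forms, and this projection does not increase norms.
Comparing the two resulting expressions for $\alpha^2$ gives
\[(\alpha^{1,1})^2\geq\int_X\omega^{1,1}\wedge\omega^{1,1}>0.\]

The complex structures on the factors make $H_1(B;\R)$ and $H^1(F;\R)$ into Hermitian spaces whose symplectic forms are the intersection form and the cup product.
Split $\phi=\phi'+\phi''$ into complex linear and antilinear parts.
Using Hilbert--Schmidt norms of real linear maps, we have
\[2\tr\beta_\phi=\|\phi'\|^2-\|\phi''\|^2.\]
This is the Hodge decomposition of the mixed part, and the summand of type $(1,1)$ is the one with negative square.
So $\alpha^{1,1}=(a,b,\phi')$, and therefore $2ab>\|\phi'\|^2$.

The map $A$ is the composition of $\phi$ with its symplectic adjoint, which has the same norm as $\phi$.
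The sum of the absolute values of the eigenvalues of $A$ is at most its trace norm.
Hence
\[2\sigma(\phi)\leq\|\phi\|^2=\|\phi'\|^2+\|\phi''\|^2.\]
Adding the last two displayed relations gives $\|\phi'\|^2\geq\sigma(\phi)+\tr\beta_\phi$.
\end{proof}

The inequality $\sigma(\phi)>|\tr\beta_\phi|$ is an open condition.
It holds, for example, whenever $A$ has real eigenvalues of both signs.
For such $\phi$ the range
\[2(\tr\beta_\phi)^+<2ab<\sigma(\phi)+\tr\beta_\phi\]
is nonempty.
By Theorem~\ref{mt:general}, almost every class with $a,b>0$ in this range is symplectic.
None of these classes contains a form taming a product complex structure.

\section{Symplectic classes with a factor of nonpositive area}\label{se:negative}

\subsection{Generic flux}
We first justify the term generic.
By Kronecker's theorem, almost every $(2g+1)$--tuple of vectors in $\R^{2g}$ generates a dense subgroup.
Since $H_1(B;\Z)$ has only countably many subgroups, almost every $\phi$ is generic.

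\begin{lemma}\label{le:dense}
Suppose $\phi$ is generic and $h\geq n+g$.
Then there are symplectic bases of $H_1(B;\Z)$ for which
\[\big(\phi(x_1),\phi(y_1),\ldots,\phi(x_n),\phi(y_n)\big)\]
is arbitrarily close to any given element of $H^1(F;\R)^{2n}$.
\end{lemma}

\begin{proof}
Let $L$ be a unimodular summand of rank at least $2g+2$, with basis $e_1,e_2,\ldots$.
If $w$ is in the span of $e_2,e_3,\ldots$, then $e_1+w$ is primitive.
That span has rank at least $2g+1$, so these primitive vectors have dense image under $\phi$.
Choose $x_1$ among them with $\phi(x_1)$ close to its target.

The vectors $y\in L$ with $\ai(x_1,y)=1$ form a coset of a subgroup of rank at least $2g+1$.
They also have dense image, and we choose $y_1$ among them in the same way.
Start with $L=H_1(B;\Z)$, and repeat in the orthogonal complement of the vectors already chosen.
At each of the $n$ steps the rank is at least $2(h-n+1)\geq2g+2$.
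\end{proof}

The next proposition lets us pass from a single example to almost every class with larger base area and larger volume.

\begin{proposition}\label{pr:monotone}
Let $B_0$ have genus $n$, where $h\geq n+2g$, and let $\alpha_0=(1,b_0,\phi_0)$ lie in the closure of $\cS(B_0)$.
Then every class $\alpha=(1,b,\phi)$ on $B\times F$ with generic flux, $b>b_0$ and $\alpha^2>\alpha_0^2$ is symplectic.
\end{proposition}

\begin{proof}
The inequalities are strict, so we may perturb $\alpha_0$ and assume that it lies in the open set $\cS(B_0)$.
By Lemma~\ref{le:dense}, we can write $B=B_0\#B_1$ so that the restriction $\phi_0'$ of $\phi$ to $H_1(B_0;\Z)$ is as close to $\phi_0$ as we like.
In particular, we can arrange that $\alpha_0'=(1,b_0,\phi_0')$ lies in $\cS(B_0)$ and satisfies $(\alpha_0')^2<\alpha^2$.

Let $\phi_1$ be the restriction of $\phi$ to $H_1(B_1;\Z)$, and put $\alpha_1=(1,b-b_0,\phi_1)$.
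By Equation~\eqref{eq:square},
\[\alpha_1^2=\alpha^2-(\alpha_0')^2>0.\]
Both areas of $\alpha_1$ are positive, and $B_1$ has genus $h-n\geq2g$.
So $\alpha_1\in\cS(B_1)$ by Theorem~\ref{mt:all}.
Lemma~\ref{le:sum} now shows that $\alpha$ is symplectic.
\end{proof}

\subsection{Two models}
Fix a cyclic covering of degree $g-1$ from $F$ to a surface $F_2$ of genus two.

\begin{lemma}\label{le:graphs}
Let $d\geq1$, and let $B_0$ have genus $d(g-1)+1$.
The closure of $\cS(B_0)$ contains a class with $b_0=-d$ and $\alpha_0^2=2d$.
\end{lemma}

\begin{proof}
Choose an orientation-reversing covering $p\co B_0\to F$ with $d$ sheets.
Compose $p$ with each deck transformation of $F\to F_2$.
The graphs of these maps are disjoint sections $C_1,\ldots,C_{g-1}$ of $B_0\times F\to B_0$.
Each has intersection number $1$ with $F$, intersection number $-d$ with $B_0$, and self-intersection $d(2g-2)$.
So the Poincar\'e dual of $\frac1{g-1}\sum_i[C_i]$ has $a_0=1$, $b_0=-d$ and square $2d$.
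We show that this class is in the closure of $\cS(B_0)$.

Let $\kappa$ be an area form on $B_0$ of area $d(2g-2)$.
Identify disjoint neighborhoods of the $C_i$, fiberwise over $B_0$, with unit disk bundles.
On each, let $r$ be the radius and let $\theta$ be a connection form with $d\theta=-2\pi\kappa$.
Take a nondecreasing function $f(r)$ that equals $-1$ near $0$ and equals $0$ near $1$.
On each neighborhood put
\[\tau=\frac1{2\pi}\,d(f\theta)=\frac{f'}{2\pi}\,dr\wedge\theta-f\kappa.\]
This extends smoothly over the $C_i$, and extends by zero to a closed form dual to $\sum_i[C_i]$.
It is nonnegative on the fibers, and
\[\tau\wedge\tau=-\frac{ff'}{\pi}\,dr\wedge\theta\wedge\kappa\geq0.\]

Let $\rho$ be an area form on $F$, and put $\omega_0=\rho+N\kappa$.
Then
\[\tau\wedge\omega_0=-f\,\kappa\wedge\rho+\frac{f'}{2\pi}\,dr\wedge\theta\wedge(\rho+N\kappa).\]
On the compact support of $f'$, the form $dr\wedge\theta\wedge\kappa$ is a positive volume form.
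So $\tau\wedge\omega_0\geq0$ for large $N$.
For such $N$ and every $\delta>0$, the form $\tau+\delta\omega_0$ is symplectic and positive on the fibers.
Rescale it to have fiber area one, and let $\delta$ tend to zero.
\end{proof}

\begin{lemma}\label{le:flat}
There is an integer $k\geq1$, independent of $g$, with the following property.
If $N\geq1$ and $B_0$ has genus $Nk+1$, then the closure of $\cS(B_0)$ contains a class with $b_0=-N/(g-1)$ and $\alpha_0^2=0$.
\end{lemma}

\begin{proof}
Give $F_2$ area one.
By Theorem~\ref{th:banyaga}, there are $f_1,f_2\in\Sympo(F_2)$ with
\[\int_{F_2}\Fl(f_1)\wedge\Fl(f_2)=-1.\]
Their commutator has zero flux.
By the same theorem, its inverse is a product of $k$ commutators in $\Ham(F_2)$, for some $k\geq1$.
This relation defines a flat $F_2$--bundle over a surface $B'$ of genus $k+1$.

Let $\nu$ be the closed form on $B'\times F_2$ from Section~\ref{ss:flux}, and write its class as $(1,b',\phi')$.
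The last $k$ handles carry no flux, so $\tr\beta_{\phi'}=-1$.
Since $\nu\wedge\nu=0$, Equation~\eqref{eq:square} gives $b'=-1$.

Pull $\nu$ back to $B_0\times F$, using an orientation-preserving $N$--fold covering $B_0\to B'$ and the covering $F\to F_2$.
Divide by $g-1$ to get a form $\nu_0$.
It has fiber area one, base area $-N/(g-1)$ and square zero, and it is positive on the fibers.
If $\kappa$ is an area form on $B_0$, then $[\nu_0+\delta\kappa]\in\cS(B_0)$ for every $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:negative}]
Genericity and both pairs of inequalities are invariant under positive scaling, so assume $a=1$.

Suppose that~\eqref{eq:wall} holds, and put $d=\lfloor|b|\rfloor+1$.
Then $b>-d$ and $\alpha^2>2d$.
We also have $d(g-1)\leq h-1-4(g-1)$, so
\[d(g-1)+1+2g\leq h-2g+4\leq h.\]
Hence Proposition~\ref{pr:monotone} applies to the class in Lemma~\ref{le:graphs}.

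Suppose instead that~\eqref{eq:volume} holds, with $k$ as in Lemma~\ref{le:flat}.
Put $N=\lfloor(h-2g-1)/k\rfloor$.
Then
\[N>\frac{h-2g-1-k}{k}\geq(g-1)|b|.\]
So $N\geq1$ and $b>-N/(g-1)$.
Since $Nk+1+2g\leq h$ and $\alpha^2>0$, Proposition~\ref{pr:monotone} applies to the class in Lemma~\ref{le:flat}.
\end{proof}

\end{document}
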